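\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vset}{\mathcal{V}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\heavy}{\operatorname{heavy}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\polylog}{\operatorname{polylog}}
\begin{document}

\title{Nearly Logarithmic Hardness for Buy-at-Bulk Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{buy-at-bulk network design}, one routes flow between given pairs of
vertices in an undirected graph, and each edge charges a concave function of its
load. The problem is \emph{uniform} if these functions are all multiples of a
single one. In 2004, Andrews proved that the non-uniform problem is hard to
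approximate within $(\log n)^{1/2-\eps}$ and the uniform problem within
$(\log n)^{1/4-\eps}$, unless
$\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\polylog n})$.

We double both exponents under the same assumption. The non-uniform problem is
hard to approximate within $(\log n)^{1-\eps}$, and the uniform problem within
$(\log n)^{1/2-\eps}$. We also show that hop-constrained Steiner forest has no
polylogarithmic approximation, even if the hop bound may be exceeded by a factor
of $(\log n)^{1-\eps}$. The proof has parallels with the method that Chen, Tan and Yang used
for lower bounds on flow sparsifiers. It reduces directly from 3SAT and does not
invoke the PCP theorem.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Capacity in a network is cheaper per unit when bought in large amounts. A
designer therefore wants many connections to share few links, but sharing forces
connections away from their shortest paths. Buy-at-bulk network design
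\cite{SCRS00,AA97} is the standard model of this tension.

The input is an undirected $n$-vertex graph, $k$ pairs of vertices, and a concave
cost function $f_e$ for each edge $e$. The task is to route the demand of every
pair so as to minimize $\sum_e f_e(x_e)$, where $x_e$ is the total flow on $e$.
In the \emph{uniform} problem, $f_e=\ell_e\cdot f$ for edge lengths $\ell_e$ and
a common function $f$. In the \emph{non-uniform} problem, the functions are
unrelated.\footnote{Section~\ref{sec:prelim} has the formal definitions.}

The uniform problem has an $O(\log n)$-approximation through tree embeddings
\cite{AA97,FRT04}. The non-uniform problem has an $O(\log^4k)$-approximation
\cite{CHKS10}, and an $O(\log^3 k)$-approximation for polynomially bounded
demands \cite{KN11}. On the negative side, Andrews \cite{And04} ruled out ratios
$(\log n)^{1/2-\eps}$ and $(\log n)^{1/4-\eps}$ for the non-uniform and uniform
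problems respectively. To our knowledge, neither exponent has been improved
since. In particular, the following question has remained open.
\[
\emph{Does non-uniform buy-at-bulk admit a $(\log n)^{\alpha}$-approximation for
some constant $\alpha<1$?}
\]

\subsection{Our results}

We show that it does not, and we improve the uniform bound as well.

\begin{theorem}\label{thm:main}
Assume $\mathsf{NP}\not\subseteq\mathsf{ZPTIME}(n^{\polylog n})$, and let
$\eps>0$ be a constant. No deterministic quasi-polynomial-time algorithm
approximates
\begin{itemize}
\item non-uniform buy-at-bulk within a factor of $(\log n)^{1-\eps}$, or
\item uniform buy-at-bulk within a factor of $(\log n)^{1/2-\eps}$.
\end{itemize}
Both statements hold for unit demands. The second holds for functions $f$ with
two linear pieces.
\end{theorem}

The same instances give a bicriteria lower bound for \emph{hop-constrained
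Steiner forest}. This problem asks for a cheapest subgraph in which every pair is
joined by a path of at most $H$ edges. A polylogarithmic approximation is known
when $H$ may be exceeded by a polylogarithmic factor \cite{HHZ21,Fil21}. We show
that a nearly logarithmic excess is unavoidable.

\begin{theorem}\label{thm:hop}
Under the same assumption, for every $\eps>0$ there is an $\eta>0$ such that no
deterministic quasi-polynomial-time algorithm for hop-constrained Steiner forest
has cost ratio $2^{(\log n)^{\eta}}$ and hop slack $(\log n)^{1-\eps}$.
\end{theorem}

\textbf{Remark.} Theorem~\ref{thm:main} does not match the known algorithms. The
right exponent of $\log n$ now lies between $1/2$ and $1$ for the uniform
problem, and between $1$ and $3$ for the non-uniform problem with polynomially
bounded demands.

\subsection{Technical Overview}

Our graph has \emph{priced} edges and \emph{free} edges. Each pair owns a bundle
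of \emph{routes}. A route passes through $d$ randomly chosen priced edges, which
are shared with other pairs, and it links them by free edges of its own. If a
given formula is satisfiable, a small set of priced edges completes one route for
every pair. If it is not, we want even a far larger purchase to leave most pairs
at distance more than $g$. The ratio obtained is then about $g/d$.

Random copies of edges make the bundles overlap in a tree-like pattern up to
distance $g$, for $g$ nearly as large as $\log n$. Random copies, designated
routes and the absence of short cycles are also the ingredients of the reductions
in \cite{And04,ACGKTZ10}.

\paragraph{The obstacle: nested detours.}
Any two routes of a bundle form a cycle of length $O(d)$. A pair that is missing
a priced edge can go around it along a cycle in the bundle of another pair. Edges
missing from this detour can be avoided in the same way, and so on.

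A simple remedy is to make $d$ as large as the desired ratio $\gamma$, so that no
pair can afford a detour for most of its edges. This needs
$g\approx\gamma d\approx\gamma^2$, so it stops at $\gamma\approx\sqrt{\log n}$.
We keep $d$ much smaller than $g$, and must therefore control nested detours for
\emph{every} possible purchase.

\paragraph{The method of Chen, Tan and Yang.}
Chen, Tan and Yang \cite{CTY26} prove a statement about \emph{every} contraction
of a random regular graph. They first use a union bound over all partitions to
establish a law governing one step of cluster growth. The bound works because the
graph carries more entropy than a partition does. They then iterate this law
level by level, and the outcome is decided by a race between the size of the
clusters and the length of the paths inside them.

Like them, we take a union bound, over purchases in place of partitions, and our
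analysis of nested detours involves a similar race. The race is run for the
opposite outcome: they need size to grow quickly relative to length, and we need
it to grow slowly.

\subsubsection*{Phase 1. One level: a union bound over all purchases}

A route is useful for short detours only if a large part of it is already
available. Given a set $S$ of priced edges, we define a closure $\overline S$
that accounts for every systematic way of making half of a route available. Any
other route falls halfway into $\overline S$ with probability $2^{-\Omega(d)}$.
Describing $S$ takes far fewer than $d$ bits per edge. So for all large $S$ at
once, there are fewer than $|S|$ such \emph{exceptional} routes.

The closure is algebraic. Each priced edge is a copy of a point of $\F^{m+1}$,
and each route samples its edges from a low-degree curve. The points with many
copies in $S$ lie on a hypersurface of moderate degree, and a curve either lies
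in this hypersurface or meets it rarely.

\subsubsection*{Phase 2. Many levels: size against length}

Let $S_0$ be the purchase, and let $S_{j+1}$ consist of $S_j$ and the priced
edges of its exceptional routes. Two quantities compete.
\begin{itemize}
\item \emph{Size.} Each level multiplies our bound on $|S_j|$ by $d+1$.
\item \emph{Length.} Every edge that has a detour of length at most $(d/4)^j$
belongs to $\overline{S_j}$.
\end{itemize}
When the length reaches $g$, the size has grown by only $(gd)^{O(1)}$, and a
single hypersurface still suffices. If half of the pairs had short paths, this
hypersurface would contain many of our curves. A power series argument then
extracts a satisfying assignment.

\subsection{Related Work}

\paragraph{Other results on network design.}
When all pairs share a sink, the uniform problem has a constant-factor
approximation \cite{GMM09}. The non-uniform problem then has an
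$O(\log k)$-approximation \cite{MMP08} and is hard within $\Omega(\log\log n)$
\cite{CGNS08}. Dinitz, Kortsarz and Raz \cite{DKR16} use label cover instances of
large girth to prove hardness for spanners, in the setting where the stretch
bound must be met exactly. A union bound over all clusterings, of the kind used
in \cite{CTY26}, appears earlier in \cite{CT24}.

\paragraph{Algebraic tools.}
Our encoding of 3SAT by a polynomial identity is standard \cite{BFLS91,BS08}.
Interpolating a hypersurface through a list of values and lifting one of its
simple roots is the approach of \cite{Sud97,AS03,HKSS24}. The closure operator is
a version of the finite-degree Zariski closure of Nie and Wang \cite{NW15}, which
builds on Dvir's work on Kakeya sets \cite{Dvi09}. We prove the forms of these
results that we need.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $[a]=\{1,\dots,a\}$. Graphs are undirected and may
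have parallel edges. (Subdividing the free edges of our instances makes them
simple and affects only constant factors.)

\paragraph{Buy-at-bulk.}
An instance consists of a graph, pairs $(s_i,t_i)$ for $i\in[k]$, and
non-decreasing concave functions $f_e$ with $f_e(0)=0$. All our demands are equal
to one. A solution sends one unit of flow from $s_i$ to $t_i$ for every $i$. Its
cost is $\sum_ef_e(x_e)$, where $x_e$ is the total flow on $e$. Our proofs apply
whether or not flows may be split. An instance is uniform if $f_e=\ell_e f$ for
all $e$.

\paragraph{Hop-constrained Steiner forest.}
An instance consists of a graph with non-negative edge costs, a set of pairs, and
an integer $H$. Let $\mathrm{OPT}$ be the least cost of a subgraph joining every
pair by a path of at most $H$ edges. An algorithm has cost ratio $\alpha$ and hop
slack $\lambda$ if it returns a subgraph of cost at most $\alpha\cdot\mathrm{OPT}$
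that joins every pair by a path of at most $\lambda H$ edges.

\paragraph{Polynomials.}
We use two standard facts about a finite field $\F$ with $q$ elements.

\begin{lemma}[Schwartz--Zippel]\label{lem:sz}
A nonzero polynomial of total degree at most $a$ vanishes on at most an $a/q$
fraction of the points of its domain.
\end{lemma}

\begin{lemma}[Hensel lifting]\label{lem:hensel}
Let $Q\in\F[x_1,\dots,x_m,y]$ satisfy $Q(x_0,y_0)=0$ and
$\partial_yQ(x_0,y_0)\ne0$ at a point $(x_0,y_0)\in\F^m\times\F$. There is
exactly one formal power series $\Phi\in\F[[\xi_1,\dots,\xi_m]]$ with
$\Phi(0)=y_0$ and $Q(x_0+\xi,\Phi(\xi))=0$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main} for Non-uniform Costs}\label{sec:main}

All our results follow from one reduction. Consider a graph whose edges are
divided into priced and free edges, and let $S$ be a set of priced edges. An
\emph{$S$-path} is a path whose priced edges all belong to $S$.

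\begin{theorem}\label{thm:gap}
Fix an integer $c\ge5$. Let $\varphi$ be a 3-CNF formula with $N$ variables,
where $N$ is sufficiently large, and put
\[
h=\lceil\log N\rceil,\qquad g=h^c,\qquad \Gamma=\lfloor2^{h^2/10}\rfloor .
\]
In randomized time $2^{O(h^{c+4})}$ one can construct a graph $G$ with priced and
free edges, $k$ pairs of vertices, and integers $b$ and $d=O(h^4)$, with the
following properties. Every pair is joined by a path of at most $2d+1$ edges, and:
\begin{itemize}
\item If $\varphi$ is satisfiable, there is always a set $S$ of $b$ priced edges
such that each pair has an $S$-path with at most $d$ priced edges and at most
$d+1$ free edges. No two of these paths share a free edge.
\item If $\varphi$ is unsatisfiable, then with probability $1-o(1)$ the following
holds for every set $S$ of at most $\Gamma b$ priced edges. Fewer than $k/2$ pairs
have an $S$-path with at most $g$ edges.
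\end{itemize}
\end{theorem}

We first deduce the non-uniform part of Theorem~\ref{thm:main}. Let $f_e(x)=x$ on
free edges. On priced edges, let $f_e(0)=0$ and $f_e(x)=k/b+x$ for $x>0$.

If $\varphi$ is satisfiable, the optimum is at most $k+(2d+1)k=(2d+2)k$. Suppose
that $\varphi$ is unsatisfiable and the second conclusion of
Theorem~\ref{thm:gap} holds. A solution of cost at most $gk/2$ would use at most
$gb\le\Gamma b$ priced edges. More than $k/2$ pairs would then be routed on paths
of more than $g$ edges, which alone costs more than $gk/2$. So the optimum exceeds
$gk/2$.

The gap is $g/(4d+4)=\Omega(h^{c-4})$, while $\log n=O(h^{c+4})$. If
$\eps(c+4)>8$, the gap exceeds $(\log n)^{1-\eps}$ for large $N$. An algorithm
with this ratio thus yields a quasi-polynomial-time test that accepts every
satisfiable formula and rejects an unsatisfiable one with probability $1-o(1)$.

A rejection by this test is always correct. After amplification, the test can
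also be used to find a satisfying assignment with high probability, one variable
at a time. Both answers can therefore be certified, and
$\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\polylog n})$.

\textbf{Organization of this section.}
Section~\ref{subsec:curves} turns $\varphi$ into a family of curves, and
Section~\ref{subsec:graph} turns the curves into a random graph.
Section~\ref{subsec:union} contains the union bound over purchases.
Section~\ref{subsec:complete} proves Theorem~\ref{thm:gap} using two lemmas whose
proofs are given in Sections~\ref{sec:race} and~\ref{sec:algebra}. All
inequalities between parameters are meant for sufficiently large $N$.

\subsection{Construction of the hard instance: curves}\label{subsec:curves}

Let $q$ be a prime with $2^{h^2}\le q\le2^{h^2+1}$, and let $\F$ be the field with
$q$ elements. Put
\[
w=3h+3,\qquad m=w+1,\qquad \delta=3w(w+4).
\]

Name the variables of $\varphi$ by strings in $\{0,1\}^h$. Encode a clause as
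$r=(u_1,u_2,u_3,\sigma_1,\sigma_2,\sigma_3)\in\{0,1\}^w$, where the clause is
satisfied by an assignment $A$ exactly when $A(u_i)=\sigma_i$ for some $i$. We
split any $r\in\F^w$ into blocks in the same way. Let $\chi$ be the multilinear
polynomial that is $1$ on the codes of clauses of $\varphi$ and $0$ on the rest of
$\{0,1\}^w$.

For $r\in\F^w$, define $w+3$ points of $\F^m$ by
\[
z_i(r)=(u_i,0,\dots,0)\quad(i\in[3]),\qquad z_{3+j}(r)=(r,j)\quad(j\in[w]).
\]
Each of them is an affine function of $r$. Define also
\[
\Psi(r;y_1,\dots,y_{w+3})=\chi(r)\prod_{i=1}^3(y_i-\sigma_i)
-\sum_{j=1}^w r_j(r_j-1)\,y_{3+j}.
\]
A polynomial $P$ on $\F^m$ is a \emph{witness} if
$\Psi\big(r;P(z_1(r)),\dots,P(z_{w+3}(r))\big)=0$ for all $r\in\F^w$.

\begin{lemma}\label{lem:witness}
If $\varphi$ is satisfiable, there is a witness of degree at most $3w$. If there
is a witness of any degree, then $\varphi$ is satisfiable.
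\end{lemma}

\begin{proof}
Let $\hat A$ be the multilinear extension of a satisfying assignment. The
polynomial $\chi(r)\prod_i(\hat A(u_i)-\sigma_i)$ has degree at most $2w$ and
vanishes on $\{0,1\}^w$. Dividing it successively by the polynomials $r_j(r_j-1)$
leaves a multilinear remainder that vanishes on $\{0,1\}^w$, and so is zero. The
polynomial therefore equals $\sum_jr_j(r_j-1)G_j(r)$ with $\deg G_j\le2w$.
Interpolating in the last coordinate gives a polynomial $P$ of degree at most
$3w$ with $P(r,0)=\hat A(r_1,\dots,r_h)$ and $P(r,j)=G_j(r)$ for $j\in[w]$. This
is a witness.

Conversely, let $P$ be a witness. Put $A(u)=P(u,0,\dots,0)$ if this value is $0$
or $1$, and $A(u)=0$ otherwise. At the code $r$ of a clause, the sum in $\Psi$ is
zero and $\chi(r)=1$. Hence $P(z_i(r))=\sigma_i$ for some $i\in[3]$, and $A$
satisfies the clause.
\end{proof}

\paragraph{Constraints and answers.}
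Let $Z(\tau)=\prod_{i=1}^{w+3}(\tau-i)$. Let $I_r(\tau)$ be the curve in $\F^m$ of
degree at most $w+2$ with $I_r(i)=z_i(r)$ for $i\in[w+3]$. A \emph{constraint} is
a triple $\kappa=(r,v,v')\in\F^w\times\F^m\times\F^m$. Its curve is
\[
C_\kappa(\tau)=I_r(\tau)+Z(\tau)\,(v+\tau v').
\]
This curve has degree at most $w+4$, and $C_\kappa(i)=z_i(r)$ for $i\in[w+3]$.

An \emph{answer} to $\kappa$ is a polynomial $p\in\F[\tau]$ of degree at most
$\delta$ with $\Psi(r;p(1),\dots,p(w+3))=0$. Every constraint has an answer, since
we may take $p(1)=\sigma_1$ and $p(4)=\dots=p(w+3)=0$. The \emph{lifted curve} of
an answer is the map $\tau\mapsto(C_\kappa(\tau),p(\tau))\in\F^{m+1}$.

\paragraph{Hypersurfaces.}
Put $D=\lfloor q/(40(w+4))\rfloor$ and $L=\lfloor\sqrt q\rfloor$. Let $\vset$ be
the space of polynomials $Q(x,y)$ on $\F^m\times\F$ with total degree at most $D$
in $x$ and degree at most $L$ in $y$. For every $Q\in\vset$ and every lifted
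curve,
\begin{equation}\label{eq:degree}
\deg_\tau Q(C_\kappa(\tau),p(\tau))\le D(w+4)+L\delta\le q/20 .
\end{equation}
Moreover, since $m\log(80m(w+4))=O(h\log h)=o(\log q)$,
\begin{equation}\label{eq:dim}
\dim\vset=(L+1)\binom{D+m}{m}\ge
\sqrt q\,\Big(\frac{q}{80m(w+4)}\Big)^m\ge q^{m+0.4}.
\end{equation}

The next lemma is proved in Section~\ref{sec:algebra}.

\begin{lemma}\label{lem:algebra}
Suppose that $\varphi$ is unsatisfiable, and let $Q\in\vset$ be nonzero. At most
a quarter of the constraints have an answer on whose lifted curve $Q$ vanishes.
\end{lemma}

\subsection{Construction of the hard instance: graph and pairs}
\label{subsec:graph}

Put
\[
\Lambda=q^{w+2m+\delta+1},\qquad d=8\lceil\log\Lambda\rceil,\qquad
\Delta=\Lambda d,\qquad \rho=2g+1,\qquad X=\Delta^{2\rho+2}.
\]
Then $d=\Theta(h^4)$ and $\log X=O(h^{c+4})$. The graph $G$ is built as follows.
\begin{enumerate}
\item For every point of $\F^{m+1}$, create $X$ priced edges, called its
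\emph{copies}. Each priced edge $e$ has two new endpoints $e^-$ and $e^+$.
\item For every constraint, create $X$ pairs. Each pair $i$ has two new vertices
$s_i$ and $t_i$.
\item For every pair $i$ and every answer $p$ to its constraint $\kappa$, create
a \emph{route} with $d$ \emph{slots}. Each slot independently picks a uniform
$\tau\in\F$ and then a uniform copy of the point $(C_\kappa(\tau),p(\tau))$. If
the slots pick $e_1,\dots,e_d$, add the $d+1$ new free edges
\[
s_ie_1^-,\quad e_1^+e_2^-,\quad\dots,\quad e_{d-1}^+e_d^-,\quad e_d^+t_i .
\]
\end{enumerate}
A route is thus a walk of $2d+1$ edges from $s_i$ to $t_i$. The \emph{bundle}
$\Theta_i$ is the union of the routes of pair $i$.

There are $k=q^{w+2m}X$ pairs, at most $\Lambda X$ routes and at most $\Delta X$
slots. Each pair has at most $\Delta$ slots. We set $b=q^mX$, so that there are
$qb$ priced edges. The construction takes time $2^{O(h^{c+4})}$.

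\paragraph{Tree-like pairs.}
Let $J$ be the bipartite multigraph whose \emph{nodes} are the pairs and the
priced edges. It has one \emph{link} for each slot, joining the pair of that slot
to the priced edge it picks. A pair is \emph{tree-like} if the nodes within
distance $\rho$ of it induce a tree in $J$. Two parallel links count as a cycle.

\begin{lemma}\label{lem:tree}
With probability $1-o(1)$, at most $k/10$ pairs are not tree-like.
\end{lemma}

\begin{proof}
Suppose that pair $i$ is not tree-like. A breadth-first tree of its ball and one
link outside that tree give a simple path from $i$ with at most $2\rho$ links,
together with a further link between two nodes of the path.

We bound the expected number of such configurations by revealing their slots in
order. These slots are distinct and hence independent. A step from a pair can be
made in at most $\Delta$ ways. A step from a priced edge $e$ uses one of at most
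$\Delta X$ slots, and that slot picks $e$ with probability at most $1/X$. So every
step contributes a factor of at most $\Delta$. The further link is a slot of a
pair on the path, and it must pick a priced edge on the path. It contributes at
most $(2\rho+1)^2\Delta/X$.

Summing over the length of the path, pair $i$ fails to be tree-like with
probability at most
\[
(2\rho+1)^3\Delta^{2\rho+1}/X=(2\rho+1)^3/\Delta=o(1).
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{A union bound over all purchases}\label{subsec:union}

For $A\subseteq\F^{m+1}$, let $\cl(A)$ be the set of common zeros of all
polynomials in $\vset$ that vanish on $A$. Then $A\subseteq\cl(A)$, and $\cl$ is
monotone.

\begin{lemma}\label{lem:closure}
If a lifted curve is not contained in $\cl(A)$, then at most $q/20$ values of
$\tau$ are mapped into $\cl(A)$.
\end{lemma}

\begin{proof}
Some $Q\in\vset$ vanishes on $\cl(A)$ but not at some point of the curve. Its
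restriction to the curve is a nonzero polynomial, which has degree at most $q/20$
by \eqref{eq:degree}.
\end{proof}

\begin{definition}
Let $S$ be a set of priced edges. Let $\heavy(S)$ be the set of points with at
least $X/20$ copies in $S$. Let $\overline S$ consist of $S$ and all copies of the
points in $\cl(\heavy(S))$.

A route is \emph{explained} by $S$ if its lifted curve is contained in
$\cl(\heavy(S))$. It is \emph{exceptional} for $S$ if it is not explained by $S$,
but at least $d/2$ of its slots pick edges of $\overline S$.
\end{definition}

The map $S\mapsto\overline S$ is monotone, and all priced edges of an explained
route lie in $\overline S$.

\begin{lemma}\label{lem:union}
With probability $1-o(1)$, the following holds for every integer $\nu$ with
$b\le\nu\le qb$. Every set of at most $\nu$ priced edges has fewer than $\nu$
exceptional routes.
\end{lemma}

\begin{proof}
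Fix $S$. Whether $S$ explains a route does not depend on the random choices.
Consider a slot of an unexplained route. By Lemma~\ref{lem:closure}, it picks a
point of $\cl(\heavy(S))$ with probability at most $1/20$. Any other point is not
heavy, so a random copy of it is in $S$ with probability less than $1/20$. The
slot therefore picks an edge of $\overline S$ with probability at most $1/10$.
The route is exceptional with probability at most
\[
2^d\cdot10^{-d/2}\le2^{-d/2}\le\Lambda^{-4},
\]
and different routes are independent.

Now fix $\nu$. The number of sets of at most $\nu$ priced edges is at most
$(\mathrm{e}qb/\nu)^\nu\le(\mathrm{e}q)^\nu$. The number of sets of $\nu$ routes
is at most $(\mathrm{e}\Lambda X/\nu)^\nu\le(\mathrm{e}\Lambda)^\nu$. So the
statement fails for $\nu$ with probability at most
\[
(\mathrm{e}q)^\nu(\mathrm{e}\Lambda)^\nu\Lambda^{-4\nu}\le\Lambda^{-\nu}.
\]
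The sum of these bounds over $\nu\ge b$ is $o(1)$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:gap}}\label{subsec:complete}

Given a set $S_0$ of priced edges, define its \emph{levels}
$S_0\subseteq S_1\subseteq\cdots$ as follows. The set $S_{j+1}$ consists of $S_j$
and all priced edges of the routes that are exceptional for $S_j$. The next lemma
is proved in Section~\ref{sec:race}.

\begin{lemma}\label{lem:race}
Let $R$ be an integer with $(d/4)^R\ge g$. If a tree-like pair has an $S_0$-path
with at most $g$ edges, then one of its routes has all its priced edges in
$\overline{S_R}$.
\end{lemma}

\paragraph{Satisfiable formulas.}
Let $P$ be a witness of degree at most $3w$. Let $S$ consist of all copies of the
points $(x,P(x))$ with $x\in\F^m$, so that $|S|=b$. For every constraint $\kappa$,
the polynomial $P(C_\kappa(\tau))$ has degree at most $\delta$ and is an answer.
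All priced edges on the routes of this answer lie in $S$. Each such route contains
a path with at most $d$ priced edges and at most $d+1$ free edges, and different
routes have different free edges.

\paragraph{Unsatisfiable formulas.}
Assume the conclusions of Lemmas~\ref{lem:tree} and~\ref{lem:union}, and let
$|S_0|\le\Gamma b$. Let $R$ be the least integer with $(d/4)^R\ge g$, and put
$\nu_j=(d+1)^j\,\Gamma b$. We have $\Gamma\le q^{0.1}$ and
\[
(d+1)^R\le(d/4)^{2R}\le(gd)^2\le q^{0.1}.
\]
Hence $b\le\nu_j\le q^{0.2}b$ for $0\le j\le R$.

If $|S_j|\le\nu_j$ and $j\le R$, Lemma~\ref{lem:union} shows that $S_j$ has fewer
than $\nu_j$ exceptional routes, so $|S_{j+1}|\le\nu_j+d\nu_j=\nu_{j+1}$. By
induction, $|S_R|\le\nu_R$, and $S_R$ has fewer than $\nu_R\le k/10$ exceptional
routes. By \eqref{eq:dim},
\[
|\heavy(S_R)|\le20\nu_R/X\le20q^{m+0.2}<\dim\vset .
\]
So some nonzero $Q\in\vset$ vanishes on $\heavy(S_R)$, and therefore on
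$\cl(\heavy(S_R))$.

Consider a pair that has an $S_0$-path with at most $g$ edges. By
Lemma~\ref{lem:race}, it is of one of three kinds.
\begin{itemize}
\item It is not tree-like. There are at most $k/10$ such pairs.
\item It has a route that is exceptional for $S_R$. There are at most $k/10$ such
pairs.
\item It has a route that is explained by $S_R$. Then $Q$ vanishes on the lifted
curve of an answer to its constraint. Every constraint has the same number of
pairs, so by Lemma~\ref{lem:algebra} there are at most $k/4$ such pairs.
\end{itemize}
The total is less than $k/2$, which proves Theorem~\ref{thm:gap}.\qed

\section{Proof of Lemma~\ref{lem:race}}\label{sec:race}

Let $i_0$ be a tree-like pair. Let $T$ be the tree induced in $J$ by the nodes
within distance $\rho=2g+1$ of $i_0$, rooted at $i_0$. Pairs lie at even depths,
so every pair $i$ of $T$ has all its links in $T$. Its slots therefore pick
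distinct priced edges. It follows that $\Theta_i$ is a union of internally
disjoint $s_i$--$t_i$ paths, namely the routes of $i$.

Let $G_T$ be the union of the bundles of the pairs in $T$. We claim that every
path from $s_{i_0}$ with at most $g$ edges lies in $G_T$. Every vertex of $G$
belongs to one node of $J$. Crossing a priced edge does not change this node.
Crossing a free edge of pair $i$ moves between nodes that are equal or adjacent
to $i$. So all priced edges on the path, and all pairs whose free edges it uses,
are within distance $2g$ of $i_0$. This proves the claim.

\subsection{The structure of detours}

For a priced edge $e$ in $T$, let $W(e)$ consist of $e$ and the bundles of all
pairs below $e$ in $T$. Because $T$ is a tree, only the vertices $e^-$ and $e^+$
of $W(e)$ can be incident to edges of $G_T$ outside $W(e)$. Let $\len(e)$ be the
least number of edges on an $S_0$-path from $e^-$ to $e^+$ in $W(e)$, or $\infty$
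if there is none.

\begin{lemma}\label{lem:detour}
\leavevmode
\begin{enumerate}
\item If $i_0$ has an $S_0$-path with at most $g$ edges, then it has a route
whose priced edges $e$ satisfy $\sum_e\len(e)\le g$.
\item Let $e\notin S_0$ be a priced edge in $T$ with $\len(e)<\infty$. Then $e$
lies on a route whose other $d-1$ priced edges $e'$ are in $T$ and satisfy
$\sum_{e'}\len(e')\le\len(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a pair $i$ in $T$, let $U_i$ be the union of $\Theta_i$ and the graphs $W(e')$
over the children $e'$ of $i$. Consider a simple $S_0$-path $\pi$ in $U_i$ between
two vertices of $\Theta_i$. If $\pi$ uses an edge of $W(e')$, then its edges in
$W(e')$ form a single subpath between the two endpoints of $e'$. This subpath has
at least $\len(e')$ edges. Replacing every such subpath by $e'$ gives a simple
path $\pi'$ in $\Theta_i$ with the same ends. The values $\len(e')$ of the
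children of $i$ on $\pi'$ sum to at most the number of edges of $\pi$.

For the first statement, take $i=i_0$, so that $U_i=G_T$. The only simple
$s_i$--$t_i$ paths in $\Theta_i$ are the routes, so $\pi'$ is a route.

For the second statement, let $\pi$ be a path attaining $\len(e)$. It avoids $e$,
since $e\notin S_0$. The graph $W(e)$ is the union of $e$ and the graphs $U_i$
over the children $i$ of $e$, and any two of these share only $e$ and its
endpoints. So $\pi$ lies in a single $U_i$, and $\pi'$ joins $e^-$ to $e^+$ in
$\Theta_i-e$. Every vertex of $\Theta_i$ other than $s_i$ and $t_i$ has degree
two in $\Theta_i$. Hence $\pi'$ contains all other edges of the route of $i$
through $e$. The priced edges among them are children of $i$.
\end{proof}

\subsection{Climbing the levels}

\begin{lemma}\label{lem:levels}
Let $e$ be a priced edge in $T$ and let $j\ge0$. If $\len(e)\le(d/4)^j$, then
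$e\in\overline{S_j}$.
\end{lemma}

\begin{proof}
We use induction on $j$. If $e\in S_0$, there is nothing to prove. Otherwise take
the route given by the second part of Lemma~\ref{lem:detour}. Its other $d-1$
priced edges each have $\len(e')\ge1$, so $j\ge1$.

Fewer than $d/4$ of these edges have $\len(e')>(d/4)^{j-1}$. By induction, at
least $d-1-d/4\ge d/2$ of them lie in $\overline{S_{j-1}}$. The route is therefore
either explained by $S_{j-1}$ or exceptional for it. In the first case
$e\in\overline{S_{j-1}}$, and in the second case $e\in S_j$. Both sets are
contained in $\overline{S_j}$.
\end{proof}

By the first part of Lemma~\ref{lem:detour}, pair $i_0$ has a route on which every
priced edge satisfies $\len(e)\le g\le(d/4)^R$. By Lemma~\ref{lem:levels}, all
these edges lie in $\overline{S_R}$. This proves Lemma~\ref{lem:race}.\qed

\section{Proof of Lemma~\ref{lem:algebra}}\label{sec:algebra}

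Call a constraint \emph{covered} if $Q$ vanishes on the lifted curve of one of its
answers, and fix one such answer $p_\kappa$ for each covered $\kappa$. By
\eqref{eq:degree}, $Q(C_\kappa(\tau),p_\kappa(\tau))$ is then the zero polynomial.
We assume that more than a quarter of the constraints are covered and construct a
witness. By Lemma~\ref{lem:witness}, this contradicts the unsatisfiability of
$\varphi$.

\subsection{Finding a simple root on many curves}

Write $Q_j=\partial_y^{\,j}Q$, and note that $Q_j\in\vset$. Let $L'\le L$ be the
degree of $Q$ in $y$, and let $a(x)\ne0$ be the coefficient of $y^{L'}$. Then
$Q_{L'}=L'!\cdot a(x)$, and $L'!\ne0$ in $\F$ because $L'<q$.

Suppose that $\kappa$ is covered and $a(C_\kappa(\tau))$ is not the zero
polynomial. Then $Q_0$ vanishes identically on the lifted curve of $p_\kappa$, and
$Q_{L'}$ does not. Let $j(\kappa)\ge0$ be the least $j$ such that $Q_{j+1}$ does
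not vanish identically on it.

Choose $\kappa$ and $\tau_0\in\F$ independently and uniformly, and put
$x_0=C_\kappa(\tau_0)$. Consider the following events.
\begin{enumerate}
\item The constraint $\kappa$ is covered.
\item We have $\tau_0\notin[w+3]$ and $a(x_0)\ne0$.
\item We have $Q_{j(\kappa)+1}(x_0,p_\kappa(\tau_0))\ne0$.
\end{enumerate}
The first event has probability more than $1/4$. For $\tau_0\notin[w+3]$, the
point $x_0$ is uniform in $\F^m$, since $Z(\tau_0)\ne0$ and $v$ is uniform. By
Lemma~\ref{lem:sz}, the second event fails with probability at most
$(w+3+D)/q\le1/20$. If the first two events hold, then $j(\kappa)$ is defined. By
\eqref{eq:degree}, the probability that they hold and the third fails is at most
$1/20$. So all three hold with probability at least $1/7$.

Fix values of $\tau_0$ and $x_0$ for which the conditional probability of the
three events is at least $1/7$. Then $\tau_0\notin[w+3]$ and $a(x_0)\ne0$. Under
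this conditioning, $(r,v')$ is uniform in $\F^w\times\F^m$ and determines
\[
v=\frac{x_0-I_r(\tau_0)}{Z(\tau_0)}-\tau_0v'.
\]
Substituting this value gives
\begin{equation}\label{eq:param}
C_\kappa(\tau)-x_0=(\tau-\tau_0)\big(\alpha_r(\tau)+Z(\tau)\,v'\big),
\end{equation}
where $\alpha_r(\tau)$ is a vector of polynomials in $\tau$ whose coefficients are
affine functions of $r$.

When the three events hold, $y_0=p_\kappa(\tau_0)$ is a root of the nonzero
polynomial $Q(x_0,\cdot)$. So $y_0$ takes at most $L\le\sqrt q$ values. It also
determines $j(\kappa)$, as the least $j$ with $Q_{j+1}(x_0,y_0)\ne0$.

We can therefore fix $y_0$, $j$, and a set of \emph{good} parameters $(r,v')$ of
density at least $1/(7\sqrt q)$, such that $Q_j(x_0,y_0)=0$ and
$\partial_yQ_j(x_0,y_0)\ne0$, and such that every good parameter satisfies
\begin{equation}\label{eq:good}
p_\kappa(\tau_0)=y_0\qquad\text{and}\qquad
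Q_j(C_\kappa(\tau),p_\kappa(\tau))\equiv0 .
\end{equation}

\subsection{Lifting the root to a witness}

Apply Lemma~\ref{lem:hensel} to $Q_j$ at $(x_0,y_0)$. Write the resulting series
as $\Phi=\sum_{i\ge0}\Phi_i$, where $\Phi_i$ is homogeneous of degree $i$.

For a good parameter, both $p_\kappa(\tau)$ and $\Phi(C_\kappa(\tau)-x_0)$ are
power series in $\tau-\tau_0$ with constant term $y_0$. By \eqref{eq:good} and the
definition of $\Phi$, both are roots of $Q_j(C_\kappa(\tau),y)$. The uniqueness
part of Lemma~\ref{lem:hensel}, used in the single variable $\tau$, gives
\begin{equation}\label{eq:series}
p_\kappa(\tau)=\Phi(C_\kappa(\tau)-x_0).
\end{equation}

Put $\delta'=\delta(w+4)$. We claim that $\Phi_i=0$ whenever $\delta<i\le\delta'$.
Let $E_i(r,v')$ be the coefficient of $(\tau-\tau_0)^i$ in
$\Phi(C_\kappa(\tau)-x_0)$. By \eqref{eq:param}, only $\Phi_0,\dots,\Phi_i$
contribute to it. So $E_i$ is a polynomial of total degree at most $i$, and its
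part of degree $i$ in $v'$ is $Z(\tau_0)^i\Phi_i(v')$.

Since $\deg p_\kappa\le\delta<i$, equation \eqref{eq:series} shows that $E_i$
vanishes on all good parameters. Their density exceeds $\delta'/q$, so $E_i=0$ by
Lemma~\ref{lem:sz}. As $Z(\tau_0)\ne0$, the claim follows.

Now define
\[
P(x)=\sum_{i=0}^{\delta}\Phi_i(x-x_0).
\]
By the claim and \eqref{eq:series}, for every good parameter the polynomials
$P(C_\kappa(\tau))$ and $p_\kappa(\tau)$ agree modulo
$(\tau-\tau_0)^{\delta'+1}$. Both have degree at most $\delta'$, so they are
equal. In particular, $P(z_i(r))=p_\kappa(i)$ for all $i\in[w+3]$.

Since $p_\kappa$ is an answer, the polynomial
\[
r\longmapsto\Psi\big(r;P(z_1(r)),\dots,P(z_{w+3}(r))\big)
\]
vanishes on at least a $1/(7\sqrt q)$ fraction of $\F^w$. Its degree is at most
$w+3\delta<\sqrt q/7$, so it is zero by Lemma~\ref{lem:sz}. Thus $P$ is a witness,
which proves Lemma~\ref{lem:algebra}.\qed

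\section{Proofs for Uniform Costs and Hop Constraints}

Both proofs use the instance of Theorem~\ref{thm:gap}. In each we exhibit a gap,
and the complexity consequence follows as in Section~\ref{sec:main}. When
$\varphi$ is unsatisfiable, we assume that the second conclusion of
Theorem~\ref{thm:gap} holds.

\begin{proof}[Proof of Theorem~\ref{thm:main} for uniform costs]
Take $c$ even, and put $\beta=\sqrt g$ and $M=k/(\beta b)$. Give free edges length
$1$ and priced edges length $\beta$, and let
\[
f(x)=\min\{x,\;M+x/\beta\}.
\]

If $\varphi$ is satisfiable, use the paths from Theorem~\ref{thm:gap}. The free
edges cost at most $(d+1)k$ in total. The priced edges cost at most
\[
\sum_{e\in S}\beta\,(M+x_e/\beta)\le\beta Mb+dk=(d+1)k .
\]
So the optimum is at most $(2d+2)k$.

Suppose that $\varphi$ is unsatisfiable and some solution costs at most
$\beta k/2$. Let $S$ be the set of priced edges with $M+x_e/\beta\le x_e$. Each
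of them costs at least $\beta M=k/b$, so $|S|\le\beta b\le\Gamma b$.

A priced edge outside $S$ costs $\beta$ per unit of flow. Every edge costs at
least $1/\beta$ per unit of flow. For more than $k/2$ pairs, every path either
uses a priced edge outside $S$ or has more than $g$ edges. Each of these pairs
accounts for a cost of at least $\min\{\beta,g/\beta\}=\beta$. The total exceeds
$\beta k/2$, a contradiction.

The gap is $\beta/(4d+4)=\Omega(h^{c/2-4})$. If $\eps(c+4)>6$, it exceeds
$(\log n)^{1/2-\eps}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hop}]
Give priced edges cost $1$ and free edges cost $0$, and let $H=2d+1$. The instance
is always feasible. Choose $c\ge5$ with $\eps(c+4)>8$, and put $\eta=1/(c+4)$. For
large $N$,
\[
(\log n)^{1-\eps}H\le g\qquad\text{and}\qquad
2^{(\log n)^\eta}=2^{O(h)}\le\Gamma .
\]
If $\varphi$ is satisfiable, then $\mathrm{OPT}\le b$. The algorithm then returns
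a subgraph of cost at most $\Gamma b$ in which every pair is within $g$ hops. If
$\varphi$ is unsatisfiable, no such subgraph exists.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{And04} M.~Andrews. Hardness of buy-at-bulk network design.
\emph{FOCS}, 2004.

\bibitem{ACGKTZ10} M.~Andrews, J.~Chuzhoy, V.~Guruswami, S.~Khanna, K.~Talwar,
and L.~Zhang. Inapproximability of edge-disjoint paths and low congestion routing
on undirected graphs. \emph{Combinatorica}, 2010.

\bibitem{AS03} S.~Arora and M.~Sudan. Improved low-degree testing and its
applications. \emph{Combinatorica}, 2003.

\bibitem{AA97} B.~Awerbuch and Y.~Azar. Buy-at-bulk network design.
\emph{FOCS}, 1997.

\bibitem{BFLS91} L.~Babai, L.~Fortnow, L.~Levin, and M.~Szegedy. Checking
computations in polylogarithmic time. \emph{STOC}, 1991.

\bibitem{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query
complexity. \emph{SIAM J. Comput.}, 2008.

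\bibitem{CHKS10} C.~Chekuri, M.~Hajiaghayi, G.~Kortsarz, and M.~Salavatipour.
Approximation algorithms for nonuniform buy-at-bulk network design.
\emph{SIAM J. Comput.}, 2010.

\bibitem{CT24} Y.~Chen and Z.~Tan. Lower bounds on $0$-extension with Steiner
nodes. arXiv:2401.09585, 2024.

\bibitem{CTY26} Y.~Chen, Z.~Tan, and M.~Yang. Lower bounds on flow sparsifiers
with Steiner nodes. \emph{STOC}, 2026. arXiv:2602.12645.

\bibitem{CGNS08} J.~Chuzhoy, A.~Gupta, J.~Naor, and A.~Sinha. On the
approximability of some network design problems. \emph{ACM Trans. Algorithms},
2008.

\bibitem{DKR16} M.~Dinitz, G.~Kortsarz, and R.~Raz. Label cover instances with
large girth and the hardness of approximating basic $k$-spanner.
\emph{ACM Trans. Algorithms}, 2016.

\bibitem{Dvi09} Z.~Dvir. On the size of Kakeya sets in finite fields.
\emph{J. Amer. Math. Soc.}, 2009.

\bibitem{FRT04} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on
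approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.},
2004.

\bibitem{Fil21} A.~Filtser. Hop-constrained metric embeddings and their
applications. \emph{FOCS}, 2021.

\bibitem{GMM09} S.~Guha, A.~Meyerson, and K.~Munagala. A constant factor
approximation for the single sink edge installation problem.
\emph{SIAM J. Comput.}, 2009.

\bibitem{HHZ21} B.~Haeupler, D~E.~Hershkowitz, and G.~Zuzic. Tree embeddings for
hop-constrained network design. \emph{STOC}, 2021.

\bibitem{HKSS24} P.~Harsha, M.~Kumar, R.~Saptharishi, and M.~Sudan. An improved
line-point low-degree test. \emph{FOCS}, 2024.

\bibitem{KN11} G.~Kortsarz and Z.~Nutov. Approximating some network design
problems with node costs. \emph{Theoret. Comput. Sci.}, 2011.

\bibitem{MMP08} A.~Meyerson, K.~Munagala, and S.~Plotkin. Cost-distance: two
metric network design. \emph{SIAM J. Comput.}, 2008.

\bibitem{NW15} Z.~Nie and A.~Y.~Wang. Hilbert functions and the finite degree
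Zariski closure in finite field combinatorial geometry.
\emph{J. Combin. Theory Ser. A}, 2015.

\bibitem{SCRS00} F.~S.~Salman, J.~Cheriyan, R.~Ravi, and S.~Subramanian.
Approximating the single-sink link-installation problem in network design.
\emph{SIAM J. Optim.}, 2000.

\bibitem{Sud97} M.~Sudan. Decoding of Reed Solomon codes beyond the
error-correction bound. \emph{J. Complexity}, 1997.

\end{thebibliography}

\end{document}
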